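\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{times}

\def\eps{\varepsilon}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\VV{\mathcal{V}}
\def\TT{\mathcal{T}}
\def\KK{\mathcal{K}}
\def\FF{\mathcal{F}}
\def\NN{\mathcal{N}}
\def\de{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Existence of the small noise inviscid limit]{Existence of the small noise inviscid limit for degenerately forced conservative systems}
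\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stationary measures of a volume-preserving system
$$
\dot x=X(x),\qquad x\in\RR^n,
$$
perturbed by a damping of size $\eps$ and a degenerate noise of size $\sqrt\eps$. Under a condition on the damping, we prove that the whole family of measures converges in total variation as $\eps\to0$. Neither ergodicity nor integrability of $X$ is assumed. The result covers the Lorenz-96 model with two forced sites, Galerkin truncations of the two-dimensional Euler equations with friction and four forced modes, and Galerkin truncations of the Navier-Stokes equations with a positive proportion of unforced modes. For anharmonic chains between two heat baths, it shows that the heat current divided by the coupling has a positive limit.

The proofs rest on a uniqueness theorem for an averaged equation posed on the first integrals of $X$ that are weakly differentiable in the forced directions.
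\end{abstract}

\maketitle

\section{Introduction}
This article concerns the limit $\eps\to0$ in stochastic differential equations such as
\begin{equation}\label{eq:quad}
\dd x=\big(B(x,x)-\eps Ax\big)\dd t+\sqrt{2\eps}\sum_{j=1}^m Z_j\,\dd W^j_t,\qquad x\in\RR^n.
\end{equation}
The matrix $A$ is positive definite, the $Z_j$ are fixed vectors, the $W^j$ are independent Brownian motions, and $B$ is a symmetric bilinear map with
$$
x\cdot B(x,x)=0,\qquad \dv B(x,x)=0.
$$
The Lorenz-96 model and the Galerkin truncations of the Navier-Stokes equations have this form. The space $F={\rm span}\{Z_1,\dots,Z_m\}$ of forced directions may be much smaller than $\RR^n$.

By the energy balance, the stationary measures $\mu_\eps$ of \eqref{eq:quad} form a tight family. Each limit point is invariant for the inviscid equation
\begin{equation}\label{eq:euler}
\dot x=B(x,x),
\end{equation}
which has infinitely many invariant measures. The \emph{selection problem} asks whether the noise picks out one of them, that is, whether $\mu_\eps$ converges without passing to a subsequence. We give the following answer.

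\begin{theorem}\label{thm:main}
Assume that $X(x)=B(x,x)$ and $Z_1,\dots,Z_m$ satisfy H\"ormander's condition, stated as {\rm(H2)} below, and that one of the following holds.
\begin{itemize}
\item[(a)] For some $\alpha\in\RR$, the range of $A-\alpha\,{\rm Id}$ is contained in $F$.
\item[(b)] For every nonzero $\xi\in F^\perp$, the bilinear form $(x,z)\mapsto\xi\cdot B(x,z)$ on $\RR^n\times F$ has rank at least $\dim F^\perp+2$.
\end{itemize}
Then there is a probability density $f_0$, positive almost everywhere and invariant for \eqref{eq:euler}, such that
$$
\lim_{\eps\to0}\|\mu_\eps-f_0\,\dd x\|_{TV}=0.
$$
Moreover, if $x^\eps$ is the stationary solution with law $\mu_\eps$ and $G:\RR^n\to\RR^l$ is a smooth conserved quantity of \eqref{eq:euler}, then the process $G(x^\eps_{t/\eps})$ converges in law in $C([0,\infty);\RR^l)$.
\end{theorem}

Condition (a) holds whenever the damping is a uniform friction. It settles the selection problem for Lorenz-96 in every dimension $n\geq4$, as soon as two adjacent sites are forced. Condition (b) allows an arbitrary $A$. It holds for the viscous Galerkin system when up to about one eighth of the modes, placed arbitrarily, are unforced, and also when only the upper half of the wave numbers is forced. Viscous truncations with just a few forced modes are not covered (see Remark \ref{rmk:open}).

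Theorem \ref{thm:main} is deduced from a result on general volume-preserving flows (Theorem \ref{thm:limit}), which also characterizes $f_0$. The same result gives the weak coupling limit of the heat current in anharmonic chains (Theorem \ref{thm:chain}).

The scaling in \eqref{eq:quad} is the one used by Kuksin \cite{K04} for the two-dimensional Navier-Stokes equations; see \cite[Section 7]{KS17} for open questions on that limit. Mattingly and Pardoux \cite{MP14} discussed the selection problem and solved it for a model in $\RR^3$ with two conserved quantities, where the limit depends on the forcing. For the class \eqref{eq:quad}, Bedrossian and Liss \cite{BL21} proved bounds on the stationary densities that are uniform in $\eps$, and a spectral gap of order $\eps$. These give compactness, but they do not compare different values of $\eps$. Recently, Sznitman and Widmayer \cite{SW26} identified the limit of the energy-enstrophy process of a Galerkin-type system with all modes forced, after adding a random stirring that makes the fast motion ergodic. Their limit is explicit, while ours in general is not. To our knowledge, convergence was not known for Lorenz-96 or for degenerately forced Galerkin systems.

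The obstacle is that the classical averaging principle \cite{FW12} requires a description of the ergodic components of the fast flow, and none is available for these models. The Dirichlet form approach of Barret and von Renesse \cite{BvR14}, which is the closest to ours in method, works on the space of connected level sets of given conserved quantities and relies on a sector condition. For nondegenerate diffusion, it is known that the first integrals in $H^1$ govern the limit of large incompressible drift \cite{BHN05}, and that the $H^1$ eigenfunctions govern relaxation \cite{CKRZ08}. A selection equation on first integrals also appears in the recent preprint \cite{KL26}.

Degenerate noise creates a further difficulty. Testing the Fokker-Planck equation against a first integral removes the fast drift, and formally yields a closed equation for the limit. However, the energy estimate controls only the derivatives along the $Z_j$, whereas the damping differentiates in all directions. We close this gap in two ways. First, a first integral that is differentiable along $Z_j$ is also differentiable along every pullback of $Z_j$ by the flow. This controls the damping wherever the linearized equation is controllable, and it suffices that the cost of control be locally square integrable. Second, uniform friction generates dilations, which map first integrals of a homogeneous field to first integrals. One can therefore regularize along the friction without any controllability.

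\subsection*{Plan of the paper}
Section \ref{sec:inviscid} deals with first integrals of the inviscid flow and proves uniqueness for the averaged equation. In Section \ref{sec:limit} we deduce the convergence of the resolvents, of the stationary measures and of the slow processes. Section \ref{sec:examples} contains the proof of Theorem \ref{thm:main} and the applications to Lorenz-96, Galerkin truncations and oscillator chains.

\subsection*{General notation}
The letter $c$ stands for a positive constant that is independent of $\eps$ and may vary between occurrences. Vector fields are identified with first order operators. We write $\ad_XV=[X,V]$, $Zg=(Z_1g,\dots,Z_mg)$ and $S=x\cdot\nabla$. Integrals are over $\RR^n$ with respect to Lebesgue measure unless otherwise indicated, and absolutely continuous measures are identified with their densities.

\subsection*{Function spaces}
Derivatives are taken in the sense of distributions. A \emph{first integral} of $X$ is a function $g\in L^1_{loc}$ with $Xg=0$. We set
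$$
\VV=\big\{g\in L^\infty:\ Xg=0,\ Zg\in L^2_{loc}\big\}.
$$
We use Friedrichs' lemma in the following form \cite[Lemma II.1]{DL89}. Let $g_\eta$ denote the standard mollification of $g$. If $V$ is a smooth vector field, $g\in L^p_{loc}$ and $1\le p<\infty$, then $V(g_\eta)-(Vg)_\eta\to0$ in $L^p_{loc}$, with bounds that depend on $V$ only through its local $C^1$ norms. As a consequence, the chain and product rules for $V$ hold for bounded functions $g$ with $Vg\in L^1_{loc}$.

\section{The inviscid flow and its first integrals}\label{sec:inviscid}
Let $X,Y$ be smooth vector fields on $\RR^n$, let $Z_1,\dots,Z_m$ be constant vector fields, and put
$$
L=\sum_{j=1}^mZ_j^2+Y.
$$
Three hypotheses are in force in Sections \ref{sec:inviscid} and \ref{sec:limit}. The first two are standard.

\begin{itemize}
\item[(H1)] $\dv X=0$ and $\dv Y$ is bounded. There is a smooth function $H\geq1$ with compact sublevel sets such that $XH=0$ and $|LH|+|ZH|\leq cH$.
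\item[(H2)] The Lie algebra generated by the fields $\ad_X^kZ_j$, with $k\geq0$ and $1\le j\le m$, spans $\RR^n$ at every point.
\end{itemize}

By (H1), the flow $\Phi_t$ of $X$ is global, preserves volume, and leaves the sets $\Omega_R=\{H<R\}$ invariant. A function $g$ is a first integral if and only if $g\circ\Phi_t=g$ almost everywhere, for each $t$. Fix $\chi\in C_c^\infty(-1,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[0,1]$. The cutoffs $\phi_R=\chi(H/R)$ satisfy
\begin{equation}\label{eq:cutoff}
X\phi_R=0,\qquad |L\phi_R|\leq c\,\mathbf 1_{\{H\geq R\}},
\end{equation}
with $c$ independent of $R\ge1$. The vector fields that annihilate a given distribution form a Lie algebra, so (H2) implies
\begin{equation}\label{eq:chow}
Xg=0\ \text{ and }\ Zg=0\quad\Longrightarrow\quad g\text{ is constant}.
\end{equation}

To state the third hypothesis, define the pullbacks $V_{j,t}(x)=D\Phi_t(x)^{-1}Z_j$ and the seminorms
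$$
|\zeta|_x^2=\sum_{j=1}^m\left(|\zeta\cdot Z_j|^2+\int_0^1|\zeta\cdot V_{j,t}(x)|^2\dd t\right),\qquad\zeta\in\RR^n.
$$
The integral term is the controllability Gramian of the linearized flow along the orbit of $x$.

\begin{itemize}
\item[(H3)] $Y=Y_1-\alpha S$, where either $\alpha=0$, or $\alpha\in\RR$ and $X$ is a homogeneous polynomial. There is $\kappa\in L^2_{loc}$ such that $|\zeta\cdot Y_1(x)|\leq\kappa(x)|\zeta|_x$ for almost every $x$ and all $\zeta$.
\end{itemize}

\subsection{Regularity of first integrals}
Invariance under the flow gives the elements of $\VV$ derivatives in unforced directions.

\begin{lemma}\label{lem:reg}
If $g\in\VV$, then $Y_1g\in L^1_{loc}$, and for every $R$
$$
\|Y_1g\|_{L^1(\Omega_R)}\leq\sqrt2\,\|\kappa\|_{L^2(\Omega_R)}\|Zg\|_{L^2(\Omega_R)}.
$$
\end{lemma}

\begin{proof}
All norms are taken over $\Omega_R$. From $g=g\circ\Phi_t$ we get $V_{j,t}g=(Z_jg)\circ\Phi_t$, and hence
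\begin{equation}\label{eq:pull}
\|V_{j,t}g\|_{L^2}=\|Z_jg\|_{L^2},\qquad\forall t\in\RR.
\end{equation}
For a smooth function $v$, (H3) with $\zeta=\nabla v(x)$ gives
\begin{equation}\label{eq:smooth}
\|Y_1v\|_{L^1}^2\leq\|\kappa\|^2_{L^2}\sum_{j=1}^m\left(\|Z_jv\|^2_{L^2}+\int_0^1\|V_{j,t}v\|_{L^2}^2\dd t\right).
\end{equation}
By Friedrichs' lemma, $V_{j,t}g_\eta\to V_{j,t}g$ in $L^2$, with bounds uniform in $t\in[0,1]$. Taking $v=g_\eta-g_{\eta'}$ in \eqref{eq:smooth} and using dominated convergence in $t$, we find that $Y_1g_\eta$ is Cauchy in $L^1$. Its limit is $Y_1g$. The estimate follows from \eqref{eq:smooth} with $v=g_\eta$ and \eqref{eq:pull}.
\end{proof}

\subsection{The averaged equation: a uniqueness result}
Our class of test functions is
$$
\TT=\big\{g\in\VV:\ g\text{ has compact support},\ Yg\in L^1\big\}.
$$
It contains the cutoffs $\phi_R$.

\begin{definition}
Let $\lambda\geq0$ and $h\in L^1$. A \emph{solution of the averaged equation} is a function $u\in\VV\cap L^1$ such that
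\begin{equation}\label{eq:avg}
\int\big(\lambda ug+Zu\cdot Zg-u\,Yg\big)=\int hg,\qquad\forall g\in\TT.
\end{equation}
\end{definition}

The next theorem is proved by renormalization \cite{DL89}. The condition $\kappa\in L^2_{loc}$ is the analogue of the square integrability of the drift in Zhikov's uniqueness theorem \cite{Z04}, and the regularization along a group of symmetries is in the spirit of \cite[Chapter 3]{LM72}.

\begin{theorem}\label{thm:unique}
For $\lambda>0$, the averaged equation has at most one solution.
\end{theorem}

\begin{proof}
Let $w$ be a solution with $h=0$. Fix $R\ge1$ and $\eta>0$, and set
$$
\phi=\phi_R,\qquad\beta(r)=\sqrt{r^2+\eta^2}-\eta,\qquad g=\beta'(w)\phi\in\VV.
$$
If $V$ is a smooth vector field and $v$ is bounded with $Vv\in L^1_{loc}$, the chain rule and an integration by parts give
\begin{equation}\label{eq:chain}
\int v\,V\big(\beta'(v)\phi\big)=I_V(v):=\int\beta(v)\,V\phi+\int\big(\beta(v)-v\beta'(v)\big)\phi\,\dv V.
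\end{equation}
The right-hand side makes sense for every bounded $v$ and is linear in $V$. We claim that
\begin{equation}\label{eq:claim}
\int\big(\lambda wg+Zw\cdot Zg\big)=I_Y(w).
\end{equation}

\medskip
\noindent$\diamond$ \emph{Case 1: $\alpha=0$}. By Lemma \ref{lem:reg}, $g\in\TT$ and $Yw\in L^1_{loc}$. Thus \eqref{eq:claim} follows from \eqref{eq:avg} and \eqref{eq:chain}.

\medskip
\noindent$\diamond$ \emph{Case 2: $X$ is homogeneous}. The dilations $D_sv(x)=v(\e^sx)$ map first integrals to first integrals. They commute with $S$ and satisfy $Z_jD_s=\e^sD_sZ_j$ and $\de_sD_s=SD_s$. Let $\rho_\delta$ be a smooth probability density supported in $(-\delta,\delta)$, with $\delta\le1$. Consider the operator $M_\delta$ and its adjoint,
$$
M_\delta=\int_\RR\rho_\delta(s)D_s\,\dd s,\qquad M_\delta^*=\int_\RR\rho_\delta(s)\e^{-ns}D_{-s}\,\dd s,
$$
and define
$$
w_\delta=M_\delta w,\qquad\gamma_\delta=\beta'(w_\delta)\phi,\qquad g_\delta=M_\delta^*\gamma_\delta.
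$$
These functions belong to $\VV$ and are bounded uniformly in $\delta$. The supports of the $g_\delta$ lie in a fixed compact set. The function $Sw_\delta=-\int_\RR\rho_\delta'(s)D_sw\,\dd s$ is bounded, and hence so are $S\gamma_\delta$ and $Sg_\delta=M_\delta^*S\gamma_\delta$. Together with Lemma \ref{lem:reg}, this shows that $g_\delta\in\TT$. Therefore
\begin{equation}\label{eq:testdelta}
\int\big(\lambda wg_\delta+Zw\cdot Zg_\delta\big)=\int w\,Y_1g_\delta-\alpha\int w\,Sg_\delta.
\end{equation}
Let $\delta\to0$. By the strong continuity of dilations, $w_\delta\to w$ and $Zw_\delta\to Zw$ in $L^2_{loc}$. Since $\beta'$ and $\beta''$ are bounded and continuous, $\gamma_\delta\to g$ and $Z\gamma_\delta\to Zg$ in $L^2$. The same then holds for $g_\delta$. Lemma \ref{lem:reg}, applied to $g_\delta-g$ and to $w$, and \eqref{eq:chain} yield
$$
\int w\,Y_1g_\delta\to\int w\,Y_1g=I_{Y_1}(w).
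$$
For the last term in \eqref{eq:testdelta} we apply \eqref{eq:chain} before passing to the limit:
$$
\int w\,Sg_\delta=\int w_\delta\,S\gamma_\delta=I_S(w_\delta)\to I_S(w).
$$
As $I_{Y_1}-\alpha I_S=I_Y$, we obtain \eqref{eq:claim} in this case too.

\medskip
By the chain rule for the $Z_j$, \eqref{eq:claim} can be written as
$$
\lambda\int w\beta'(w)\phi+\int\beta''(w)|Zw|^2\phi=\int\beta(w)L\phi+\int\big(\beta(w)-w\beta'(w)\big)\phi\,\dv Y.
$$
Here $\beta''\geq0$ and $|\beta(r)-r\beta'(r)|\leq\eta$. Letting $\eta\to0$ and using \eqref{eq:cutoff}, we get
$$
\lambda\int|w|\phi_R\leq c\int_{\{H\geq R\}}|w|.
$$
Since $w\in L^1$, the limit $R\to\infty$ gives $w=0$.
\end{proof}

\section{Inviscid limit of the stationary measures}\label{sec:limit}
We turn to the perturbed system, written in the slow time as
\begin{equation}\label{eq:sde}
\dd x=\big(\eps^{-1}X(x)+Y(x)\big)\dd t+\sqrt2\sum_{j=1}^mZ_j\,\dd W^j_t,\qquad\eps\in(0,1].
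\end{equation}
Its generator is $L_\eps=\eps^{-1}X+L$. Solutions are global because $L_\eps H=LH\leq cH$.

\subsection{Resolvents and uniform bounds}
Let $a=\|\dv Y\|_{L^\infty}$, and let $P_t^\eps$ be the Markov semigroup of \eqref{eq:sde}. For $\lambda>a$ and a finite signed measure $\mu$, define
$$
R^\eps_\lambda\mu=\int_0^\infty\e^{-\lambda t}(P_t^\eps)^*\mu\,\dd t.
$$
The operator $\lambda R_\lambda^\eps$ preserves positivity and total mass, is a contraction in total variation, and fixes every stationary measure. For a fixed Brownian path, the solution map at time $t$ is a diffeomorphism from its open domain onto its image, with Jacobian at least $\e^{-at}$. Hence $R_\lambda^\eps$ maps $L^1$ to itself, and
\begin{equation}\label{eq:Linf}
\|R_\lambda^\eps h\|_{L^\infty}\leq(\lambda-a)^{-1}\|h\|_{L^\infty}.
\end{equation}
The function $u=R_\lambda^\eps h$ is a distributional solution of
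\begin{equation}\label{eq:FP}
\lambda u+\eps^{-1}Xu-\sum_{j=1}^mZ_j^2u+\dv(uY)=h.
\end{equation}
Stationary measures solve the same equation with $\lambda=0$ and $h=0$.

By (H2), finitely many brackets of $X,Z_1,\dots,Z_m$ span $\RR^n$ on a neighborhood of $\overline{\Omega}_{2R}$. Replacing $X$ by $X+\eps Y$ changes these brackets by $O(\eps)$. They therefore span uniformly for $\eps$ below some $\eps_R>0$. We can then use the basic inequality of H\"ormander \cite{H67}, whose uniformity under such a spanning condition is established in \cite[Section 2]{BL21}.

\begin{lemma}[\cite{H67,BL21}]\label{lem:hor}
For every $R\ge1$ there are $s,c>0$ with the following property. If $\eps\leq\eps_R$, $v\in C_c^\infty(\Omega_{2R})$ and $(X+\eps Y)v=g_0+\sum_{j=1}^mZ_jg_j$ with $g_0,\dots,g_m\in L^2$, then
$$
\|v\|_{H^s}\leq c\Big(\|v\|_{L^2}+\|Zv\|_{L^2}+\sum_{j=0}^m\|g_j\|_{L^2}\Big).
$$
\end{lemma}

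Let $\lambda\ge0$ and $h\in C_c^\infty$, and let $u$ be a finite measure solving \eqref{eq:FP}. For $\eps\leq\eps_R$, H\"ormander's theorem shows that $u$ is smooth in $\Omega_{2R}$. Let $\beta\in C^2$, and let $\phi$ be a positive integer power of $\phi_R$. When \eqref{eq:FP} is multiplied by $\beta'(u)\phi$ and integrated, the term with $X$ vanishes, and we are left with
\begin{multline}\label{eq:renorm}
\lambda\int u\beta'(u)\phi+\int\beta''(u)|Zu|^2\phi\\
=\int\beta(u)L\phi+\int\big(\beta(u)-u\beta'(u)\big)\phi\,\dv Y+\int h\beta'(u)\phi.
\end{multline}
The following bound is a variant of the estimates in \cite{BL21}.

\begin{lemma}\label{lem:compact}
For every $R\ge1$ and $\lambda\geq0$ there are $s,c>0$ and an integer $b$ such that, for $u,h$ as above and $\eps\leq\eps_R$,
$$
\|\phi_R^bu\|_{H^s}+\|Z(\phi_R^bu)\|_{L^2}\leq c\big(\|u\|_{TV}+\|h\|_{L^2}\big).
$$
\end{lemma}

\begin{proof}
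Take $s$ from Lemma \ref{lem:hor} and $q\in(2,\infty)$ with $H^s\subset L^q$. Define $\theta\in(0,1)$ by $1/2=\theta/q+1-\theta$, and choose $b$ with $b\theta\leq b-2$. Put $\psi=\phi_R^b$, $v=\psi u$ and
$$
\Lambda=\|\phi_R^{b-2}u\|_{L^2}+\|h\|_{L^2}.
$$
Identity \eqref{eq:renorm} with $\beta(r)=r^2/2$ and $\phi=\psi^2$ gives $\|\psi Zu\|_{L^2}\leq c\Lambda$, and hence $\|Zv\|_{L^2}\leq c\Lambda$. Since $X\psi=0$, equation \eqref{eq:FP} implies
$$
(X+\eps Y)v=\eps\Big(\sum_{j=1}^mZ_j\big(\psi Z_ju-uZ_j\psi\big)+uL\psi-(\lambda+\dv Y)v+\psi h\Big).
$$
Lemma \ref{lem:hor} thus yields $\|v\|_{H^s}\leq c\Lambda$. By H\"older's inequality,
$$
\|\phi_R^{b-2}u\|_{L^2}\leq\|v\|_{L^q}^\theta\|u\|_{TV}^{1-\theta}\leq c\Lambda^\theta\|u\|_{TV}^{1-\theta}.
$$
As $\Lambda$ is finite, Young's inequality gives $\Lambda\leq c(\|u\|_{TV}+\|h\|_{L^2})$.
\end{proof}

\subsection{The limiting resolvent}
Compactness and uniqueness now combine to give convergence.

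\begin{proposition}\label{prop:res}
For $\lambda>a$ and $h\in L^1$, the limit $R_\lambda h=\lim_{\eps\to0}R_\lambda^\eps h$ exists in $L^1$ and is a first integral. The operator $\lambda R_\lambda$ preserves positivity and integrals. If $h\in L^1\cap L^\infty$, then $R_\lambda h$ is the unique solution of the averaged equation \eqref{eq:avg}.
\end{proposition}

\begin{proof}
Assume first that $0\leq h\in C_c^\infty$, and let $u_\eps=R_\lambda^\eps h$. By \eqref{eq:Linf} and Lemma \ref{lem:compact}, any sequence $\eps\to0$ has a subsequence along which $u_\eps\to u$ in $L^2_{loc}$ and weakly-$*$ in $L^\infty$, while $Zu_\eps\to Zu$ weakly in $L^2_{loc}$. Multiplying \eqref{eq:FP} by $\eps$ shows that $Xu=0$. With Fatou's lemma we get $u\in\VV\cap L^1$.

Let $g\in\TT$. For small $\eps$, the function $u_\eps$ is smooth near the support of $g$. Since $Xg=0$ and $\dv X=0$, we have $\int gXu_\eps=0$, so that
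$$
\int\big(\lambda u_\eps g+Zu_\eps\cdot Zg-u_\eps Yg\big)=\int hg.
$$
In the limit, $u$ solves \eqref{eq:avg}. By Theorem \ref{thm:unique}, $u$ does not depend on the subsequence, and the whole family converges in $L^2_{loc}$.

Take $g=\phi_R$ in \eqref{eq:avg} and let $R\to\infty$. By \eqref{eq:cutoff}, $\lambda\int u=\int h=\lambda\int u_\eps$. The functions being nonnegative, $u_\eps\to u$ in $L^1$.

The operators $\lambda R_\lambda^\eps$ are contractions of $L^1$, so the first two assertions follow for all $h\in L^1$ by linearity and density. If $h$ is also bounded, choose $h_k\in C_c^\infty$, bounded in $L^\infty$, with $h_k\to h$ in $L^1$. Each $h_k$ is a difference of two nonnegative functions in $C_c^\infty$, so $R_\lambda h_k$ solves \eqref{eq:avg} with datum $h_k$. By \eqref{eq:Linf} and Lemma \ref{lem:compact}, $R_\lambda h_k$ is bounded in $L^\infty$ and $ZR_\lambda h_k$ is bounded in $L^2_{loc}$. We may therefore let $k\to\infty$ in \eqref{eq:avg}.
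\end{proof}

Next we show that the limiting resolvent is irreducible, by a version of Moser's logarithmic estimate \cite{M61}.

\begin{lemma}\label{lem:pos}
If $\lambda>a$ and $h\in L^1$ is nonnegative and nonzero, then $R_\lambda h>0$ almost everywhere.
\end{lemma}

\begin{proof}
Replacing $h$ by $\min\{h,1\}$, we may assume that $h\leq1$. Choose $h_k\in C_c^\infty$ with $0\leq h_k\leq1$ and $h_k\to h$ in $L^1$. The functions $R_\lambda^\eps h_k$ take values in $[0,c_0]$, where $c_0=(\lambda-a)^{-1}$. For small $\delta>0$ let
$$
\ell=\log(1+c_0/\delta)\geq1,\qquad\beta_\delta(r)=\ell^{-1}\log(1+r/\delta).
$$
On $[0,c_0]$ we have $0\leq\beta_\delta\leq1$, $0\leq r\beta_\delta'\leq1$ and $\beta_\delta''=-\ell(\beta_\delta')^2$. The last term in \eqref{eq:renorm} is nonnegative, so
$$
\ell\int\big|Z\beta_\delta(R_\lambda^\eps h_k)\big|^2\phi_R\leq c,
$$
where $c$ depends on $R$ but not on $\delta$, $k$ or $\eps\le\eps_R$. Letting $\eps\to0$ and then $k\to\infty$, we obtain the same bound for $u=R_\lambda h$ by lower semicontinuity. As $\delta\to0$, we have $\ell\to\infty$ and $\beta_\delta(u)\to\mathbf 1_{\{u>0\}}$ boundedly. Hence $Z\mathbf 1_{\{u>0\}}=0$. This indicator function is also a first integral, so it is constant by \eqref{eq:chow}. The constant is $1$ because $\int u>0$.
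\end{proof}

\subsection{Convergence of measures and of slow processes}
We can now prove the general form of our result.

\begin{theorem}\label{thm:limit}
Assume {\rm(H1)--(H3)}, and let $\{\mu_\eps\}_{\eps\in(0,\eps_0]}$ be a tight family of stationary probability measures for \eqref{eq:sde}. Then $\mu_\eps$ converges in total variation, as $\eps\to0$, to a probability density $f_0$ with the following properties.
\begin{itemize}
\item $f_0$ is a first integral, $f_0>0$ almost everywhere, and $Zf_0\in L^2_{loc}$.
\item For each $\lambda>a$, $f_0$ is the only probability density fixed by $\lambda R_\lambda$.
\item Any probability density $f\in\VV$ satisfying
\begin{equation}\label{eq:selection}
\int Zf\cdot Zg=\int f\,Yg,\qquad\forall g\in\TT,
\end{equation}
equals $f_0$. Conversely, $f_0$ satisfies \eqref{eq:selection} if it is bounded.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:compact} with $\lambda=0$ and $h=0$, any sequence $\eps\to0$ has a subsequence along which $\mu_\eps$ converges in $L^2(\Omega_R)$ for every $R$. The limit $f$ satisfies $Zf\in L^2_{loc}$. By tightness, $f$ is a probability density and the convergence holds in total variation. Since $\lambda R_\lambda^\eps$ is a contraction that fixes $\mu_\eps$,
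$$
\|\lambda R_\lambda^\eps f-f\|_{L^1}\leq2\|f-\mu_\eps\|_{TV}\to0.
$$
By Proposition \ref{prop:res}, $f=\lambda R_\lambda f$ and $f$ is a first integral. It is positive by Lemma \ref{lem:pos}.

Let $w=w^+-w^-$ be the difference of two probability densities fixed by $\lambda R_\lambda$. If $w\neq0$, then both $w^+$ and $w^-$ are nonzero. By Lemma \ref{lem:pos},
$$
\int|w|=\lambda\int|R_\lambda w^+-R_\lambda w^-|<\lambda\int\big(R_\lambda w^++R_\lambda w^-\big)=\int|w|,
$$
which is impossible. So there is a single limit point $f_0$, and the whole family converges.

Finally, \eqref{eq:selection} is the averaged equation for $u=f$ with datum $h=\lambda f$. For a bounded density $f$, Proposition \ref{prop:res} shows that being a solution of it is equivalent to $f=\lambda R_\lambda f$.
\end{proof}

The convergence of the resolvents also gives an averaging principle.

\begin{theorem}\label{thm:process}
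Assume {\rm(H1)--(H3)}. Let $x^\eps$ solve \eqref{eq:sde}, with initial laws $\pi_\eps$ that converge in total variation to a probability density. If $G:\RR^n\to\RR^l$ is smooth and $XG=0$, then $G(x^\eps)$ converges in law in $C([0,\infty);\RR^l)$.
\end{theorem}

\begin{proof}
Since $L_\eps H\le cH$, the maximal inequality for supermartingales gives
$$
\PP\Big(\sup_{t\leq T}H(x_t^\eps)\geq R\Big)\leq\pi_\eps(H\geq r)+\e^{cT}r/R,\qquad\forall r,R,T>0.
$$
Until $x^\eps$ leaves $\Omega_R$, the It\^o process $G(x^\eps)$ has coefficients $LG$ and $\sqrt2ZG$ that are bounded independently of $\eps$. Hence its laws are tight as $\eps\to0$.

Let $g_0,\dots,g_k$ be bounded continuous functions of $G$, and set
$$
\Gamma_\eps(s_1,\dots,s_k)=\EE\big[g_0(x^\eps_0)\,g_1(x^\eps_{s_1})\cdots g_k(x^\eps_{s_1+\dots+s_k})\big].
$$
By the Markov property, the Laplace transform of $\Gamma_\eps$ at $(\lambda_1,\dots,\lambda_k)\in(a,\infty)^k$ is the total mass of
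$$
g_kR^\eps_{\lambda_k}\big(g_{k-1}\cdots R^\eps_{\lambda_1}(g_0\pi_\eps)\cdots\big).
$$
This converges by Proposition \ref{prop:res}. For any limit law of $G(x^\eps)$, the corresponding function $\Gamma$ is bounded and continuous, so it is determined by these Laplace transforms. All limit laws therefore have the same finite-dimensional distributions.
\end{proof}

\section{Examples}\label{sec:examples}
We verify the hypotheses first for the class \eqref{eq:quad}, and then for three specific models.

\subsection{Quadratic systems}
In the slow time, \eqref{eq:quad} is \eqref{eq:sde} with $X=B(x,x)$ and $Y=-Ax$. The Lie algebra in (H2) is stable under $\ad_X$. Hence, if it contains two constant fields $z$ and $z'$, it also contains
\begin{equation}\label{eq:double}
[z,[z',X]]=2B(z,z').
\end{equation}
The next lemma treats case (b) of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:rank}
Condition {\rm(b)} implies {\rm(H2)}. It also implies that there is $\kappa_0\in L^2_{loc}$ such that $|\zeta|\leq\kappa_0(x)|\zeta|_x$ for almost every $x$ and all $\zeta$.
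\end{lemma}

\begin{proof}
Let $d=\dim F^\perp$. The case $d=0$ is trivial, so let $d\geq1$. For nonzero $\xi\in F^\perp$, the restriction of $\xi\cdot B$ to $F\times F$ has rank at least $2$. Thus $F$ and the vectors $B(z,z')$ with $z,z'\in F$ span $\RR^n$, and (H2) follows from \eqref{eq:double}.

In the rest of the proof, $x$ ranges over a fixed closed ball. We first show that
\begin{equation}\label{eq:bernstein}
|\zeta\cdot B(x,Z_j)|\leq c|\zeta|_x.
\end{equation}
The fields $C_k=\ad_X^kZ_j$ are polynomial. By Hilbert's basis theorem, there are $r\geq2$ and polynomials $P_k$ such that $C_r=\sum_{k<r}P_kC_k$. The function $y(t)=\zeta\cdot V_{j,t}(x)$ has derivatives
$$
y^{(k)}(t)=\zeta\cdot D\Phi_t(x)^{-1}C_k(\Phi_t(x)),
$$
and so it solves $y^{(r)}=\sum_{k<r}P_k(\Phi_t(x))\,y^{(k)}$. On solutions of this linear equation, $\int_0^1y^2\dd t$ is a positive definite quadratic form in the initial data, and it depends continuously on $x$. Hence $|y'(0)|^2\leq c\int_0^1y^2\dd t$. This is \eqref{eq:bernstein}, since $C_1=-2B(x,Z_j)$.

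For $\xi\in F^\perp$ define $T_\xi x=(\xi\cdot B(x,Z_j))_{j\leq m}$, and let
$$
\sigma(x)=\min\big\{|T_\xi x|:\ \xi\in F^\perp,\ |\xi|=1\big\}.
$$
By (b) and compactness, the $(d+2)$-th largest singular value of $T_\xi$ is bounded below for $|\xi|=1$. Given $\tau\in(0,1)$, take a $\tau$-net of the unit sphere of $F^\perp$ with at most $c\tau^{1-d}$ points. If $\sigma(x)\leq\tau$, then $|T_\xi x|\leq c\tau$ for some $\xi$ in the net. For each such $\xi$, this confines $x$ to a set of measure at most $c\tau^{d+2}$. Therefore $\{\sigma\leq\tau\}$ has measure at most $c\tau^3$ in the ball, and $1/\sigma$ is square integrable there.

Write $\zeta=\xi+\zeta'$ with $\xi\in F^\perp$ and $\zeta'\in F$. Then $|\zeta'|\leq c|\zeta|_x$, and \eqref{eq:bernstein} gives $\sigma(x)|\xi|\leq|T_\xi x|\leq c|\zeta|_x$. Thus $|\zeta|\leq c(1+1/\sigma(x))|\zeta|_x$ on the ball, which was arbitrary.
\end{proof}

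We will use a standard moment bound, valid under (H1). If $\mu$ is stationary and $\varphi$ is smooth and constant near $+\infty$, then
\begin{equation}\label{eq:balance}
\int\big(\varphi'(H)LH+\varphi''(H)|ZH|^2\big)\dd\mu=0.
\end{equation}
Taking $\varphi$ concave and letting $\varphi'\uparrow1$, we find that, for any constant $c_1$,
\begin{equation}\label{eq:moment}
LH=c_1-Q\ \text{ with }\ Q\geq0\quad\Longrightarrow\quad\int Q\,\dd\mu\leq c_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Hypothesis (H1) holds with $H=1+|x|^2$, for which
$$
LH=2\sum_{j=1}^m|Z_j|^2-2x\cdot Ax.
$$
Stationary measures exist by the Krylov-Bogolyubov argument, and they are tight by \eqref{eq:moment}. In case (a), the field $Y_1=-(A-\alpha\,{\rm Id})x$ takes values in $F$ and $X$ is homogeneous, so (H3) holds with $\kappa=c|x|$. In case (b), Lemma \ref{lem:rank} gives (H3) with $\alpha=0$ and $\kappa=\kappa_0|Ax|$. Theorems \ref{thm:limit} and \ref{thm:process} now apply.
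\end{proof}

\begin{remark}
Equation \eqref{eq:selection} turns information on first integrals into information on $f_0$. Let $f$ be the centered Gaussian density with covariance $\theta\,{\rm Id}$, where $\theta=\sum_j|Z_j|^2/\tr A$. The function
$$
L^*f=\Big(\theta^{-2}\sum_{j=1}^m(Z_j\cdot x)^2-\theta^{-1}x\cdot Ax\Big)f
$$
has zero mean on every sphere centered at the origin. So if all elements of $\TT$ are radial, then $f$ solves \eqref{eq:selection}, and $f_0=f$. Whether they are radial in a given model is a separate question, which Theorem \ref{thm:main} does not need to decide.
\end{remark}

\subsection{The Lorenz-96 model}
The stochastic version of the model of \cite{L96} is
\begin{equation}\label{eq:L96}
\dd x_i=\big((x_{i+1}-x_{i-2})x_{i-1}-\eps x_i\big)\dd t+\sqrt{2\eps}\,q_i\,\dd W^i_t,\qquad i\in\ZZ/n\ZZ.
\end{equation}

\begin{theorem}
If $n\geq4$ and $q_1q_2\neq0$, the conclusions of Theorem \ref{thm:main} hold for \eqref{eq:L96}.
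\end{theorem}

\begin{proof}
The nonlinearity is divergence free and conserves $|x|^2$. In the canonical basis we have $2B(e_i,e_{i+1})=-e_{i+2}$, so (H2) follows from \eqref{eq:double} by induction. Condition (a) holds with $\alpha=1$.
\end{proof}

\subsection{Galerkin truncations in two dimensions}
Let $\KK=\{k\in\ZZ^2:0<|k|_\infty\leq N\}$. The phase space consists of the vorticities $(\omega_k)_{k\in\KK}$ with $\omega_{-k}=\overline{\omega_k}$, and carries the enstrophy norm. In the Fourier basis of its complexification,
$$
B(e_p,e_q)=\frac{p\wedge q}{2}\left(\frac1{|q|^2}-\frac1{|p|^2}\right)e_{p+q},\qquad Ae_k=(\alpha+\nu|k|^2)e_k.
$$
Here $p\wedge q=p_1q_2-p_2q_1$, and $e_k=0$ for $k\notin\KK$. The friction $\alpha$ and the viscosity $\nu$ are nonnegative and not both zero. As is well known, the nonlinearity is divergence free and conserves enstrophy. We fix a set $\FF=-\FF\subset\KK$ of forced modes, and assume that the $Z_j$ span the real vorticities with modes in $\FF$. Thus $d=\dim F^\perp=|\KK\setminus\FF|$.

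\begin{theorem}\label{thm:galerkin}
The conclusions of Theorem \ref{thm:main} hold in each of the following cases:
\begin{itemize}
\item[(i)] $\nu=0$, $N\geq2$, and $\FF$ contains $\pm(1,0)$ and $\pm(1,1)$;
\item[(ii)] $\FF=\KK$, or at most $(N+1)(N-3)/2$ of the $4N(N+1)$ modes are unforced;
\item[(iii)] $N\geq21$, and $\FF$ contains every $k\in\KK$ with $|k|_\infty>N/2$.
\end{itemize}
In particular, the stationary energy-enstrophy process converges in law on the time scale $1/\eps$.
\end{theorem}

\begin{proof}
Condition (a) holds in case (i), and (H2) is checked as in \cite{EM01}. By \eqref{eq:double}, two non-collinear modes of different lengths generate their sum, if it lies in $\KK$. We obtain in turn $(0,1)$, $(2,1)$, $(2,0)$, $(1,-1)$ and their opposites. All the other modes are reached from $(\pm1,\pm1)$ by adding $\pm(1,0)$ and $\pm(0,1)$ to modes off the axes.

In the remaining cases we verify (b). For an unforced mode $k$, let
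$$
\NN(k)=\big\{q\in\FF:\ k-q\in\KK,\ k\wedge q\neq0,\ |k-q|\neq|q|\big\}.
$$
Take $\xi\in F^\perp\setminus\{0\}$. Extend the scalar product bilinearly to the complexification; this does not change the rank of $\xi\cdot B$. Let $k$ be the largest mode, in the lexicographic order, with $\xi\cdot e_k\neq0$. It is unforced. The matrix
$$
\big(\xi\cdot B(e_{k-q'},e_q)\big)_{q,q'\in\NN(k)}
$$
has nonzero diagonal entries. Its entries with $q>q'$ vanish, because then $k+q-q'>k$. So the rank in (b) is at least $|\NN(k)|$, and it suffices to show that $|\NN(k)|\geq d+2$.

There are $(2N+1-|k_1|)(2N+1-|k_2|)$ lattice points $q$ with $|q|_\infty\leq N$ and $|k-q|_\infty\leq N$. To obtain $\NN(k)$ we remove the unforced modes and the points on two lines, one of which contains $0$ and $k$. Hence
$$
|\NN(k)|\geq(2N+1-|k_1|)(2N+1-|k_2|)-2(2N+1)-d.
$$
The product is always at least $(N+1)^2$, so $|\NN(k)|\geq d+2$ when $2d\leq(N+1)(N-3)$. This proves (ii), as (b) is vacuous for $d=0$. In case (iii), the product is at least $(3N/2+1)^2$ and $d\leq(N+1)^2-1$. It is then enough that $N^2/4-5N-3\geq0$, which holds for $N\geq21$.
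\end{proof}

\begin{remark}\label{rmk:open}
When $\nu>0$ and only a few modes are forced, (H1) and (H2) still hold, but we have not been able to verify (H3). The linearized equation fails to be controllable at some steady states, and we do not know whether the cost of control is square integrable. The selection problem remains open in that case, as it does for the untruncated equations.
\end{remark}

\subsection{Anharmonic chains between heat baths}
Our last example is not of the form \eqref{eq:quad}. For $N\ge2$, consider the potential
$$
U(q)=\sum_{i=1}^NU_i(q_i)+\sum_{i=1}^{N-1}V_i(q_{i+1}-q_i),
$$
where the $U_i$ and $V_i$ are smooth, with second derivatives between two positive constants. We normalize $U$ so that its minimum is $U(0)=0$. The end particles are coupled with strength $\eps$ to baths at temperatures $T_1>T_N>0$:
\begin{equation}\label{eq:osc}
\dd q_i=p_i\,\dd t,\qquad\dd p_i=-\de_iU(q)\,\dd t+\mathbf 1_{i\in\{1,N\}}\big(-\eps p_i\,\dd t+\sqrt{2\eps T_i}\,\dd W_t^i\big).
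\end{equation}
The heat current in a stationary state $\mu_\eps$ is $J_\eps=\eps\big(T_1-\int p_1^2\,\dd\mu_\eps\big)$. Positivity of the current at fixed coupling goes back to \cite{EPR99}, for a related model of the baths. We apply the entropy production argument of that paper to the limit $f_0$.

\begin{theorem}\label{thm:chain}
For small $\eps$, the system \eqref{eq:osc} has stationary measures $\mu_\eps$, and they converge in total variation as $\eps\to0$. Moreover, the limit $J=\lim_{\eps\to0}J_\eps/\eps$ exists, and
$$
0<J\leq\frac{T_1-T_N}{2}.
$$
Equality holds if and only if the limiting measure is the Gibbs measure at temperature $(T_1+T_N)/2$.
\end{theorem}

\begin{proof}
Let $x=(q,p)$ and $H=1+|p|^2/2+U(q)$, and let $X$ be the Hamiltonian field of $H$. Here $Y=-p_1\de_{p_1}-p_N\de_{p_N}$, and the noise fields are $\sqrt{T_i}\,\de_{p_i}$ for $i\in\{1,N\}$. We have
$$
LH=T_1+T_N-p_1^2-p_N^2,\qquad\dv Y=-2.
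$$
Thus (H1) holds, and so does (H3), since $Y$ takes values in the span of the noise fields. Furthermore, $[X,\de_{p_i}]=-\de_{q_i}$ and $[X,\de_{q_i}]=\sum_k(\de_i\de_kU)\de_{p_k}$. The Hessian of $U$ is tridiagonal, with nonvanishing entries next to the diagonal. By induction along the chain, (H2) holds even with only one of the two noise fields.

\medskip
\noindent$\diamond$ \emph{Tightness}. Along the flow of $X$ we have $\ddot p=-\nabla^2U(q(t))\,p$. We claim that
\begin{equation}\label{eq:obs}
|p(0)|^2+|\dot p(0)|^2\leq c\int_0^1p_1(t)^2\dd t.
\end{equation}
Otherwise, normalize a sequence of counterexamples so that the left-hand side equals $1$. Along a subsequence, the functions $p$ converge in $C^1([0,1])$ and the Hessians converge weakly-$*$ in $L^\infty$. The limit is a nonzero solution with $p_1\equiv0$ of a tridiagonal system whose entries next to the diagonal are negative almost everywhere. Its equations give $p_2\equiv0,\dots,p_N\equiv0$ in turn, a contradiction.

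By uniform convexity, $|q(0)|\leq c|\dot p(0)|$. Since $X$ is globally Lipschitz, the solution of \eqref{eq:osc} starting from $x$ satisfies $\EE\sup_{t\leq1}|x_t-\Phi_t(x)|^2\leq c(\eps^2|x|^2+\eps)$. Hence \eqref{eq:obs} gives, for small $\eps$,
\begin{equation}\label{eq:obs2}
|x|^2\leq c+c\,\EE\int_0^1p_1(t)^2\dd t.
\end{equation}
By the energy balance, the time averages of $\EE p_1^2$ are bounded for each $\eps$. By \eqref{eq:obs2}, so are those of $\EE|x_t|^2$, and the Krylov-Bogolyubov argument provides a stationary measure. Integrating \eqref{eq:obs2} against any such measure and using \eqref{eq:moment}, we get $\int|x|^2\dd\mu_\eps\leq c$. Theorem \ref{thm:limit} now gives $\mu_\eps\to f_0$.

\medskip
\noindent$\diamond$ \emph{Convergence of the current}. Identity \eqref{eq:balance} passes to the limit $f_0$. Use it with $\varphi'=\chi(\cdot/R)$ and let $R\to\infty$. Since $|ZH|^2$ is integrable, the mean of $p_1^2+p_N^2$ equals $T_1+T_N$ under both $\mu_\eps$ and $f_0$. Each of the two means is lower semicontinuous, so each of them converges. Writing $\theta_i=\int p_i^2f_0$, we conclude that $J$ exists and
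\begin{equation}\label{eq:J}
J=T_1-\theta_1=\theta_N-T_N.
\end{equation}

\medskip
\noindent$\diamond$ \emph{Bounds on the current}. Let $\rho\in C_c^\infty(0,\infty)$ with $0\leq\rho\leq1$. Define $\beta$ by $\beta''(r)=\rho(r)^2/r$ and $\beta(0)=\beta'(0)=0$. Then $0\leq r\beta'-\beta\leq r$ and $0\leq\beta\leq c_\rho r$. For the density $f_\eps$ of $\mu_\eps$ in $\Omega_{2R}$, \eqref{eq:renorm} and \eqref{eq:cutoff} give
$$
\int\beta''(f_\eps)|Zf_\eps|^2\phi_R\leq2+c\,c_\rho\,\mu_\eps(H\geq R).
$$
Let $\eps\to0$, using that $f_\eps\to f_0$ strongly and $Zf_\eps\to Zf_0$ weakly in $L^2_{loc}$. Then let $R\to\infty$ and $\rho\uparrow1$. The result is
\begin{equation}\label{eq:fisher}
T_1\mathcal I_1+T_N\mathcal I_N\leq2,\qquad\mathcal I_i=\int\frac{|\de_{p_i}f_0|^2}{f_0}.
\end{equation}
Since $\int p_i\de_{p_i}f_0=-1$, the Cauchy-Schwarz inequality gives $\mathcal I_i\geq1/\theta_i$. Equality means that $\de_{p_i}(\e^{H/\theta_i}f_0)=0$. In that case $f_0$ is proportional to $\e^{-H/\theta_i}$, by \eqref{eq:chow} for the single field $\de_{p_i}$.

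Thus $T_1/\theta_1+T_N/\theta_N\leq2$. By \eqref{eq:J}, this is equivalent to
$$
J\big(2J-(T_1-T_N)\big)\leq0,
$$
so $0\leq J\leq(T_1-T_N)/2$. At either endpoint, \eqref{eq:fisher} forces $\mathcal I_i=1/\theta_i$ for both $i=1$ and $i=N$. Then $f_0$ is the Gibbs density at temperature $\theta_1=\theta_N=(T_1+T_N)/2$, and $J=(T_1-T_N)/2$. In particular $J\neq0$. Conversely, if $f_0$ is this Gibbs density, then \eqref{eq:J} gives $J=(T_1-T_N)/2$.
\end{proof}

\end{document}
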